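\documentclass[reqno, 11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Hamiltonian volume minimization in Hofer neighborhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Lagrangian submanifold which minimizes volume among its $C^\infty$-small exact deformations minimizes volume in a whole ball for the Hofer distance, and likewise for the spectral distances. In particular, the inequality conjectured by Oh holds in such a ball around every product torus in $\C^n$ and every Lagrangian torus orbit in $\C P^n$. The proof applies the homotopy of continuations for Lagrangian immersions \cite{ak}, \cite{ch2} to a family of small immersed spheres.
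\end{abstract}

\maketitle

\section{\bf Introduction}

Let $(M^{2n},\omega)$ be a symplectic manifold which is closed or has a convex end, and let $g$ be a Riemannian metric compatible with $\omega$. Let $L\subset M$ be a closed connected Lagrangian submanifold. We write $\varphi_H$ for the time one map of a compactly supported Hamiltonian $H$, and $\cL$ for the set of all images $\varphi_H(L)$. The letter $d$ stands for any one of the following distances on $\cL$. Each infimum runs over the $H$ with $\varphi_H(L_0)=L_1$, and $\bar H$ generates the inverse isotopy.
\begin{itemize}
\item[(H)] The {\it Hofer distance} $d(L_0,L_1):=\inf\|H\|$, where $\|H\|$ is the time integral of $\max H-\min H$.
\item[(A)] The {\it ambient spectral distance} $\inf(c_M(H)+c_M(\bar H))$, if $M$ is closed and monotone.
\item[(I)] The {\it interior spectral distance} $\inf(c_{L_0}(H)+c_{L_0}(\bar H))$, if $M$ is closed and $L$ is monotone with minimal Maslov number at least $2$ and $QH(L)\neq0$.
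\end{itemize}
Here $c_M$ and $c_{L_0}$ are the spectral invariants of the fundamental classes over $\mathbb{Z}_2$. These distances are invariant under Hamiltonian diffeomorphisms and are at most the Hofer distance (\cite{ch3}, \cite{ks}, \cite{lz}).

In a Weinstein neighborhood of $L$, let $\Gamma_F$ be the graph of $dF$. We call $L$ a {\it smooth local minimizer} if $\vol(\Gamma_F)\geq\vol(L)$ for all $F$ in some $C^\infty$-neighborhood of $0$. This is a condition on very special competitors. A Lagrangian which is $d$-close to $L$ need not be a graph, nor even lie near $L$. Nevertheless we prove:

\begin{thm}\label{main}
$L$ is a smooth local minimizer if and only if there is $\varepsilon>0$ such that
\[
\vol(L')\geq\vol(L)\quad\mbox{for all }L'\in\cL\mbox{ with }d(L,L')<\varepsilon.
\]
\end{thm}

No nondegeneracy is assumed, and in the cases (H) and (A) there is no monotonicity or rationality condition on $L$. The theorem follows from a finite dimensional reduction. Recall that $L$ is {\it Hamiltonian stationary} if $F=0$ is a critical point of $\vol(\Gamma_F)$.

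\begin{thm}\label{red}
Let $L$ be Hamiltonian stationary, and let $l$ be the sum of the index and the nullity of the second variation on functions modulo constants. There is a family $L_\tau=\Gamma_{F_\tau}$, defined for $\tau\in\R^l$ near $0$, with $F_\tau\to F_0=0$ in $C^\infty$ as $\tau\to0$, which has the following property. For every $\delta>0$ there is $\varepsilon>0$ such that each $L'\in\cL$ with $d(L,L')<\varepsilon$ and $\vol(L')<\vol(L)+\varepsilon$ satisfies, for some $|\tau|<\delta$,
\[
\vol(L')>\vol(L_\tau)\quad\mbox{or}\quad L'=L_\tau.
\]
\end{thm}

Let $T(a_1,\dots,a_n)\subset\C^n$ be the product of round circles enclosing the areas $a_i$.

\begin{cor}\label{tori}
Let $L$ be a product torus in $\C^n$, or a Lagrangian orbit of the standard torus action on $\C P^n$, with the standard metrics. There is $\varepsilon>0$ such that $\vol(\varphi_H(L))\geq\vol(L)$ in each of the following cases:
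\begin{itemize}
\item[(i)] $\|H\|<\varepsilon$;
\item[(ii)] $M=\C P^n$ and $d_{C^0}(\varphi_H,{\rm id})<\varepsilon$;
\item[(iii)] $M=\C^n$, $H$ is supported in a given ball, and $d_{C^0}(\varphi_H,{\rm id})<\varepsilon$, where $\varepsilon$ depends on the ball.
\end{itemize}
Equality holds only if $\varphi_H(L)$ is congruent to $L$.
\end{cor}

The study of volume in a Hamiltonian isotopy class was begun by Oh \cite{oh1}, \cite{oh2}, who proved:

\begin{thm}
The product tori in $\C^n$ and the Clifford torus in $\C P^n$ are Hamiltonian stationary and have nonnegative second variation.
\end{thm}

He conjectured that they minimize volume in $\cL$. Viterbo \cite{vi} found a counterexample among the product tori by means of Chekanov's classification \cite{ch1}, and Iriyeh and Ono \cite{io} extended it:

\begin{thm}
If the $a_i$ take at least three different values, then $T(a_1,\dots,a_n)$ does not minimize volume in $\cL$.
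\end{thm}

For the Clifford torus, lower bounds with a non-optimal constant are discussed in \cite{vi} and \cite{de}. In $\C^2$ the sharp inequality holds for smooth local variations \cite{els} and for Hamiltonian stationary competitors \cite{an}; see also \cite{ly}. \c{C}ineli, Ginzburg and G\"urel \cite{cgg} introduced the study of volume in the topology of $d$, and proved lower semicontinuity for monotone tori and for certain homogeneous $M$. To our knowledge the exact inequality on a $d$-ball was not known for any of Oh's tori with $n\geq3$. We settle this local form of the conjecture in all dimensions, including for the tori where the global form fails. We do not prove the global conjecture for the Clifford torus, and our $\varepsilon$ is not explicit.

The next example shows why the distance matters. Let $L=T(1,1+b,1+c)$ with $b,c>0$ and $b/c$ irrational. By \cite{ch1}, the pairs $(b',c')$ with $T(1,1+b',1+c')\in\cL$ are dense in $(0,\infty)^2$; see \cite[Section 2]{acls}. Thus $\cL$ contains tori of smaller volume which are arbitrarily $C^\infty$-close to $L$. They are graphs of closed forms that are not exact. A proof of Theorem \ref{main} must therefore recover exactness from the smallness of $d(L,L')$, with an error below the size of the second variation.

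To do this we intersect $L'$ with small immersed spheres, each of which meets $L$ in two points. Following Akaho \cite{ak} and Chekanov \cite{ch2}, we count strips which never switch sheets and whose energy is below the bubbling threshold. The two intersection points then persist. When there are no others, the continuation is a $2\times2$ matrix. The valuation of its determinant is a Lipschitz function of the sphere, and an average of these functions is an approximate primitive for $L'$, in the spirit of a graph selector. A blow-up argument finishes the proof.

Averaging intersection numbers over a family of Lagrangians is an idea of Kleiner and Oh \cite{oh1}, and it was combined with filtered Floer theory in \cite{cgg}. The treatment of the spectral distances uses the continuation elements of Kislev and Shelukhin \cite{ks}. The statement of Theorem \ref{red} is modelled on White's theorem for minimal submanifolds \cite{wh}; compare also \cite{mr}.

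\section{\bf Volume in a Weinstein neighborhood}

Identify a neighborhood of $L$ symplectically with a neighborhood of $U:=\{(q,p)\in T^*L:|p|\leq r_0\}$, so that the fibers are $g$-orthogonal to $L$. Norms, $\nabla$ and integrals over $L$ refer to $g|_L$, and $|Z|$ is the measure of $Z\subset L$. The constants $C,c>0$ depend only on these data.

Let $\vol_0$ be the volume for the Sasaki metric. Since $g$ is compatible, it agrees with the Sasaki metric along $L$. Hence $d\vol=(1+O(|p|))d\vol_0$ on $n$-dimensional submanifolds of $U$. For $L'\in\cL$, let $j\in[0,1]$ be the Jacobian of the projection $\pi:L'\cap U\to L$ with respect to $\vol_0$.

A Lagrangian plane transverse to the fiber is the graph of a symmetric tensor $S$, and on it $j=\det(1+S^2)^{-1/2}$. For $|S|\leq1$, its $g$-volume density over $L$ has the expansion
\begin{equation}\label{taylor}
\sqrt{\det(1+S^2)}+\langle b,p\rangle+R(p,S)+O\bigl(|p|(|p|^2+|S|^2)\bigr).
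\end{equation}
Here $b$ is a vector field on $L$, and $R$ is the sum of a form bilinear in $(p,S)$ and a form quadratic in $p$. So $L$ is Hamiltonian stationary if and only if $\dv b=0$, and the quadratic part of $\vol(\Gamma_F)$ is
\[
Q(F):=\int_L\tfrac12|\nabla^2F|^2+R(dF,\nabla^2F).
\]

Let $N(q)$ be the number of points of $L'\cap U$ over $q$. We define the {\it excess} of $L'$ by
\[
E:=\vol(L'\setminus U)+\int_{L'\cap U}(1-j+|p|^2)\,d\vol_0+\int_L|N-1|.
\]
It vanishes only if $L'=L$. Call a point of $L'\cap U$ {\it flat} if $|p|<r_0/2$ there and the tangent plane is a graph with $|S|<1$. Let $Y\subset L$ be the open set of those $q$ over which $L'\cap U$ has exactly one point, this point being flat. Over $Y$, the set $L'\cap U$ is the graph $Y'$ of a $1$-form $\sigma$. Put $S:=\nabla\sigma$ on $Y$, and extend $\sigma$ and $S$ by zero.

\begin{lem}\label{basic}
$|L\setminus Y|+\vol(L'\setminus Y')+\int_L(|\sigma|^2+|S|^2)\leq CE$.
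\end{lem}

\begin{proof}
At the points which are not flat, $1-j+|p|^2\geq c$, so these points have volume at most $CE$. The set $L\setminus Y$ is covered by their projection and by $\{N\neq1\}$. The flat points outside $Y'$ lie over $L\setminus Y$ and have $j\geq c$, so their volume is at most $C\int_{L\setminus Y}N\leq CE$. Finally, $1-j\geq c|S|^2$ on $Y'$.
\end{proof}

We refer to \cite{afp} for functions of bounded variation.

\begin{lem}\label{bv}
For each vector field $X$ on $L$ there is $u_X\in BV(L)$ which equals $\langle\sigma,X\rangle$ on $Y$ and satisfies
\[
\int_{L\setminus Y}|u_X|+|Du_X|(L\setminus Y)\leq C\|X\|_{C^1}E.
\]
There is also a function which equals $|\sigma|^2$ on $Y$ and has $BV$-norm at most $CE$.
\end{lem}

\begin{proof}
Let $h\geq0$ be a Lipschitz function supported in the interior of $U$ and smooth where it is positive. For almost every $\ell>0$, the set $P_\ell:=L'\cap\{h\geq\ell\}$ is a compact manifold with boundary. Let $n_\ell(q)\in\{0,1\}$ be the mod $2$ degree of $\pi|_{P_\ell}$ at $q$. It is locally constant off $\pi(\partial P_\ell)$, and $\pi$ is $1$-Lipschitz for the Sasaki metric. Hence the measure $|Dn_\ell|$ is at most the push-forward of the area of $\partial P_\ell$.

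Put $h^\sharp:=\int_0^\infty n_\ell\,d\ell$. Then $h^\sharp=h\circ\sigma$ on $Y$ and $0\leq h^\sharp\leq\max h$. The coarea formula and Lemma \ref{basic} give
\[
|Dh^\sharp|(L\setminus Y)\leq\int_{(L'\cap U)\setminus Y'}|dh|\,d\vol_0\leq C\operatorname{Lip}(h)E.
\]
Fix a cut-off function $\chi\geq0$ which is supported in the interior of $U$ and equals $1$ for $|p|\leq r_0/2$. Take $u_X:=h_+^\sharp-h_-^\sharp$, where $h_\pm$ are the positive and negative parts of $\chi\langle p,X\rangle$. For the last claim take $h=\chi|p|^2$, and note that $|d|\sigma|^2|\leq|\sigma|^2+|S|^2$ on $Y$.
\end{proof}

For a smooth compactly supported function $w$ on the bundle of Lagrangian planes in $TM$, put $W(L'):=\int_{L'}w(T_xL')\,d\vol$.

\begin{lem}\label{expand}
There is a vector field $b_w$ on $L$, linear in $w$ and with $\|b_w\|_{C^0}\leq C\|w\|_{C^3}$, such that
\[
W(L')-W(L)=\int_L\langle b_w,\sigma\rangle+O(\|w\|_{C^3}E).
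\]
In particular, $L$ is critical for $\vol+W$ among the $\Gamma_F$ if and only if $\dv(b+b_w)=0$.
\end{lem}

\begin{proof}
Expand the integrand on $Y'$ to first order in $(\sigma,S)$. By Lemma \ref{basic}, up to the stated error the difference is $\int_Y\langle\beta,\sigma\rangle+\langle A,S\rangle$, for smooth tensors $\beta$ and $A$. Write $A$ as a finite sum of terms $Z\otimes X$. On $Y$ we have $\langle Z\otimes X,S\rangle=Z\langle\sigma,X\rangle-\langle\sigma,\nabla_ZX\rangle$. Integrating $Zu_X$ by parts and using Lemma \ref{bv}, we get
\[
\int_YZ\langle\sigma,X\rangle=-\int_L\langle\sigma,X\rangle\dv Z+O(\|X\|_{C^1}\|Z\|_{C^1}E).
\]
This proves the formula. The last claim follows because $\Gamma_{\varepsilon F}$ has excess $O(\varepsilon^2)$.
\end{proof}

For a sequence $L_k$ we write $E_k$, $Y_k$, $\sigma_k$, $S_k$ for the corresponding objects.

\begin{lem}\label{compact}
Suppose $0<E_k\to0$. After passing to a subsequence, there is a $1$-form $u\in W^{1,2}$ such that $\sigma_k/\sqrt{E_k}\to u$ strongly in $L^2$ and $S_k/\sqrt{E_k}\to\nabla u$ weakly in $L^2$. Moreover, $|\{|\sigma_k|\geq r\}|=o(E_k)$ for each fixed $r>0$.
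\end{lem}

\begin{proof}
Let $X$ run over finitely many vector fields spanning $TL$. By Lemmas \ref{basic} and \ref{bv}, the functions $u_X/\sqrt{E_k}$ are bounded in $BV$. On $Y_k$ their derivatives are bounded in $L^2$. Off $Y_k$, the functions and their derivatives have mass $O(\sqrt{E_k})$. This gives a limit $u\in W^{1,2}$, the convergence of $\sigma_k/\sqrt{E_k}$ in $L^1$, and the weak convergence of $S_k/\sqrt{E_k}$.

By the last part of Lemma \ref{bv} and the compactness of $BV\subset L^1$, the functions $|\sigma_k|^2/E_k$ are uniformly integrable. So the convergence is strong in $L^2$. The measure of $\{|\sigma_k|\geq r\}$ tends to $0$, so the integral of $|\sigma_k|^2$ over this set is $o(E_k)$. This gives the last claim.
\end{proof}

\section{\bf Continuations below the bubbling threshold}

The metric $g$ plays no role in this section or the next. Let $B$ be a compact connected Riemannian manifold, possibly with boundary, and let $K$ be a closed $n$-manifold. A {\it test family} is a smooth family of Lagrangian immersions $\iota_t:K\to M$, $t\in B$, with the following properties:
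\begin{itemize}
\item $\iota_t$ is transverse to $L$, and $\iota_t^{-1}(L)$ consists of two points;
\item there are compactly supported functions $h_v$, depending smoothly and linearly on $v\in TB$, such that along any path in $B$ the immersions are moved by the Hamiltonian flow of $h_{\dot t}$.
\end{itemize}
Fix $\kappa>0$ with $\max h_v-\min h_v\leq\kappa|v|$.

As in \cite{ak}, a boundary condition on $\iota_t$ includes a continuous lift of the boundary arc to $K$. A curve therefore cannot switch sheets, and the local theory is that of an embedded Lagrangian. Fix a compatible almost complex structure $J_0$, of contact type at infinity if $M$ is not compact. We perturb it only in a fixed compact neighborhood of $L$ and of the images of the $\iota_t$.

\begin{lem}\label{hbar}
There are $\hbar>0$ and a $C^\infty$-neighborhood $\mathcal J$ of $J_0$ such that, for all $t$ and all structures in $\mathcal J$, the following holomorphic curves are constant if their energy is less than $\hbar$: spheres; half-planes with boundary on $L$ or on $\iota_t$; and strips between $L$ and $\iota_t$, for a path of structures in $\mathcal J$.
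\end{lem}

\begin{proof}
Otherwise there are nonconstant curves with energies tending to $0$ and structures tending to $J_0$. Suppose first that they are spheres or half-planes, or strips whose derivatives do not tend to $0$ uniformly. After translating and rescaling, the derivatives are locally bounded and are bounded away from $0$ at one point. Because of the lifts, the boundary stays locally in a single sheet, and the elliptic estimates apply. We obtain a nonconstant limit of zero energy, which is absurd.

If the derivatives of the strips tend to $0$ uniformly, each strip eventually lies near one of the transverse intersection points and converges to it at both ends. Its energy is then zero by Stokes' theorem.
\end{proof}

Let $\Lambda$ be the ring of series $\sum T^{a_i}$ over $\mathbb{Z}_2$ with $0\leq a_i\to\infty$, and let $\nu$ denote the least exponent. We work over $\Lambda/T^\hbar\Lambda$, with almost complex structures close to $J_0$.

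Consider Floer's equation on a disc with boundary punctures. The energy of a solution $u$ is its topological energy $\mathcal E(u)$ plus the integral along $u$ of the curvature of the Hamiltonian perturbation. The number $\mathcal E(u)$ depends only on the homotopy class and is additive under gluing. Choose a {\it shift}, that is, a number $\alpha$ greater than the integral over the disc of the maximum of the curvature, and give $u$ the weight $T^{\mathcal E(u)+\alpha}$. The exponent is greater than the energy. So the solutions which contribute modulo $T^\hbar$ have energy less than $\hbar$, and by Lemma \ref{hbar} they develop no bubbles. For generic data, their moduli spaces of dimensions $0$ and $1$ are compactified by broken solutions alone. The usual chain maps and homotopies are thus defined modulo $T^\hbar$, provided that one shift serves for the whole family of equations. This is the mechanism of \cite{ak} and \cite{ch2}; for transversality and gluing see \cite[Sections 8, 9]{se}.

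When $\iota_t$ is transverse to $\varphi_H(L)$, let $C(H,t)$ be the free module on the Hamiltonian chords from $L$ to $\iota_t$. These correspond to the points of $\iota_t^{-1}(\varphi_H(L))$. The differential counts Floer strips with weight $T^{\mathcal E(u)}$. By Lemma \ref{hbar}, $C(0,t)$ has rank $2$ and zero differential.

\begin{lem}\label{cont}
For $\delta>\|H_1-H_0\|$ there are chain maps in both directions between $C(H_0,t)$ and $C(H_1,t)$ whose compositions are homotopic to $T^\delta\,{\rm id}$.
\end{lem}

\begin{proof}
Use the Hamiltonians $H_0+\rho(H_1-H_0)$, with $\rho$ a monotone function along the strip. The two curvature bounds add up to $\|H_1-H_0\|$, so the two shifts can be chosen with sum $\delta$. For the homotopy, let $\rho$ rise from $0$ to a level in $[0,1]$ and fall back, as in \cite[Section 5]{ak}. The curvature bound is at most $\|H_1-H_0\|$ throughout. At level $0$ the isolated solutions are the constant ones.
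\end{proof}

From now on $H$ is supported in the first half of the time interval. If $t'$ is close to $t$, then $\iota_t=\varphi_G\circ\iota_{t'}$ for a $C^\infty$-small $G$ supported in the second half, with $\|G\|\leq\kappa\dist(t,t')$. Composing strips with the flow of $G$ identifies $C(H,t')$ with $C(H+G,t)$ and keeps the almost complex structures in $\mathcal J$. For $\delta>\kappa\dist(t,t')$, Lemma \ref{cont} gives a chain map
\[
P_H:C(H,t)\to C(H,t')
\]
and a map back, with compositions homotopic to $T^\delta\,{\rm id}$. We use the same shift for $P_H$ and $P_0$. This includes the case $t=t'$, with two different choices of auxiliary data.

\begin{thm}\label{retract}
Suppose $d$ is of type {\rm (H)} or {\rm (I)}. There is $a_0>0$ with the following property. If $d(L,L')<a<a_0$, there are $H$ with $\varphi_H(L)=L'$ and chain maps
\[
\Phi_t:C(0,t)\to C(H,t),\qquad\Psi_t:C(H,t)\to C(0,t),
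\]
defined whenever $\iota_t$ is transverse to $L'$, such that:
\begin{itemize}
\item[(a)] $\Psi_t\Phi_t$ is homotopic to $T^a\,{\rm id}$;
\item[(b)] $P_H\Phi_t$ is homotopic to $\Phi_{t'}P_0$;
\item[(c)] each exponent in the matrix of $\Phi_t$ is the topological energy of a strip from the input to the output, plus an element of a countable set independent of $t$.
\end{itemize}
In the case {\rm (I)}, the strips in {\rm (c)} have an additional puncture on the $L$ side.
\end{thm}

\begin{proof}
In the case (H), take $\|H\|<a$ and apply Lemma \ref{cont}, with shifts independent of $t$. For (b), use the Hamiltonians $\rho_1H+\rho_2G$ and slide the interval where $\rho_1$ varies past the one where $\rho_2$ varies. The curvature bound is the sum of the two bounds at every stage.

In the case (I) we follow \cite{ks}. Let $a_L\in(0,\infty]$ be the least positive area of a disc with boundary on $L$, and take $0<a_0<a_L/2$. Choose $H$ with $c_L(H)+c_L(\bar H)<a$. Let $H'$ and $H''$ be nondegenerate Hamiltonians close to $H$ and $\bar H$. Let $H^0$ be a small extension of a Morse function on $L$ with a single maximum $x_0$, chosen so that its chords are the critical points. Write $CF_*$ for the graded monotone Floer complexes of $(L,L)$. There are cycles $x\in CF_n(H')$ and $y\in CF_n(H'')$ which represent the unit and have actions at most $\alpha'$ and $\alpha''$, where $a/2<\alpha'+\alpha''<a$.

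The product of $x$ and $y$ lies in $CF_n(H^0)$, represents the unit, and has action less than $a$. By monotonicity, every generator of $CF_n(H^0)$ other than $x_0$ with its constant capping has action at least $a_L-\max|H^0|>a$. The unit is not zero, so the product equals $x_0$ as a chain. For the same reason, the cycle which counts discs with one output and defines the unit equals $x_0$.

Replace each capped chord of action $\mathcal A$ in $x$ by $T^{\alpha'-\mathcal A}$ times the chord, and similarly for $y$. This gives cycles with coefficients in $\Lambda$. Define $\Phi_t$ and $\Psi_t$ by counting strips with one more puncture on the $L$ side, at which $x$, respectively $y$, is inserted. The curvatures and the shifts can be taken arbitrarily small, and (c) is clear.

Now consider strips carrying both punctures. As the punctures move apart we get $\Psi_t\Phi_t$, and as they collide we get the insertion of the product of $x$ and $y$. By the previous paragraph this product is a power of $T$ times the count of discs with one output. Gluing in such a disc gives a strip of small curvature, which we deform to the unperturbed strip. Hence $\Psi_t\Phi_t$ is homotopic to $T^{a'}{\rm id}$, where $a'$ is $\alpha'+\alpha''$ plus the small shifts. We may assume $a'<a$, and multiplying $\Psi_t$ by $T^{a-a'}$ gives (a). For (b), perform the interpolation of $G$ near the $\iota_t$ side and slide it past the additional puncture.
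\end{proof}

\section{\bf Determinants of continuations}

Given $L'$, let $B'\subset B$ be the open set of those $t$ for which $\iota_t$ is transverse to $L'$ and $\iota_t^{-1}(L')$ has exactly two points.

\begin{thm}\label{det}
For each test family there is $\varepsilon>0$ such that the following holds whenever $d(L,L')<\varepsilon$.
\begin{itemize}
\item[(i)] If $\iota_t$ is transverse to $L'$, then $\sharp\,\iota_t^{-1}(L')\geq2$.
\item[(ii)] There is a $2\kappa$-Lipschitz function $s:B\to\R$ which is smooth on $B'$ and satisfies there
\begin{equation}\label{ds}
ds(v)=\sum_{x'\in\iota_t^{-1}(L')}h_v(\iota_t(x'))-\sum_{x\in\iota_t^{-1}(L)}h_v(\iota_t(x)).
\end{equation}
\end{itemize}
\end{thm}

\begin{proof}
Suppose first that $d$ is of type (H) or (I). Take $\varepsilon\leq\min\{a_0,\hbar/10\}$ so small that $P_H$ is defined for $\kappa\dist(t,t')<\varepsilon$. Fix $a$ with $d(L,L')<a<\varepsilon$. The differential of $C(0,t)$ is zero, so Theorem \ref{retract}(a) is an equality $\Psi_t\Phi_t=T^a\,{\rm id}$. The right side has determinant $T^{2a}\neq0$, which proves (i).

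For $t\in B'$, the map $\Phi_t$ is a $2\times2$ matrix, and we put
\[
s(t):=\nu(\det\Phi_t)\in[0,2a].
\]
Multiplying $\partial\Phi_t=0$ by the adjugate of $\Phi_t$ shows that the differential of $C(H,t)$ vanishes modulo $T^{\hbar-2a}$.

Let $t,t'\in B'$ and $\kappa\dist(t,t')<\delta<a$. Modulo $T^{\hbar-2a}$, all the differentials vanish, so homotopic maps are equal. It follows that $\nu(\det P_H)$ and $\nu(\det P_0)$ lie in $[0,2\delta]$, and that
\[
\det P_H\cdot\det\Phi_t\equiv\det\Phi_{t'}\cdot\det P_0\mod T^{\hbar-2a}.
\]
Both sides have valuation at most $4a<\hbar-2a$, so their valuations agree. Thus $|s(t)-s(t')|\leq2\delta$. The case $t=t'$ shows that $s(t)$ does not depend on the auxiliary data. Letting $\delta$ decrease, we get $|s(t)-s(t')|\leq2\kappa\dist(t,t')$. If $\kappa\dist(t,t')\geq a$, this inequality holds because $s$ takes values in $[0,2a]$. We extend $s$ from $B'$ to $B$ with the same Lipschitz constant.

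On a small ball in $B'$, the two inputs and the two outputs depend smoothly on $t$, and so does each of the countably many homotopy classes of strips between them. By Stokes' theorem, the topological energy of a class from $x$ to $x'$ has differential $\pm(h_v(\iota_t(x'))-h_v(\iota_t(x)))$, with a sign fixed by the conventions. The number $s(t)$ is the sum of two exponents which together involve each input and each output once. By Theorem \ref{retract}(c), the difference between $\pm s$ and a primitive of the right side of \eqref{ds} takes only countably many values on the ball. It is continuous, hence constant. After changing the sign of $s$ if necessary, we have (ii).

Finally let $d$ be of type (A). The diagonal $\Delta\subset(M\times M,\omega\oplus-\omega)$ satisfies the assumptions of (I), and $c_M(H)=c_\Delta(H\oplus0)$ by \cite{lz}. Apply what we have proved to $\Delta$, its image under $\varphi_H\times{\rm id}$, and the test family $\iota_t\times{\rm id}_L$ with the functions $h_v\oplus0$. The intersection points correspond to those of $\iota_t$ with $L$ and with $\varphi_H(L)$, and transversality is preserved.
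\end{proof}

\section{\bf Test spheres}

For distinct $y,y'\in\R^n$, define two functions on $\{\eta\in\R^n:|\eta|\leq3\}$ by
\[
G_\pm(\eta):=\tfrac12\langle y+y',\eta\rangle\pm\Bigl(\theta_1(|\eta|)+\tfrac12\theta_2(|\eta|)\langle y-y',\eta\rangle\Bigr).
\]
Here $\theta_1,\theta_2$ are smooth on $[0,3)$ and equal $1$ on $[0,2]$, while $\theta_1=(9-|\eta|^2)^{3/2}$ and $\theta_2=0$ near $3$. The two graphs $\{(\nabla G_\pm(\eta),\eta)\}$ form a Lagrangian immersion of the sphere $\{|\eta|^2+\zeta^2=9\}$ into $T^*\R^n$. Indeed, near $\zeta=0$ it is given by $(\eta,\zeta)\mapsto(\frac12(y+y')-3\zeta\eta,\eta)$. Its part with $|\eta|\leq2$ consists of the two fiber discs over $y$ and $y'$. We use the three spheres given by the pairs among
\[
y_1=0,\qquad y_2=(1,0,\dots,0),\qquad y_3=2y_2.
\]

Let $B$ be the manifold of triples $t=(q,e,\xi)$, where $q\in L$, $e:\R^n\to T_qL$ is an isometry, and $\xi\in\R^n$ with $|\xi|\leq\frac12$. Fix a metric on $B$. On the fiber $B_q$ over $q$, let $\mu_q$ be the product of the invariant probability measure on frames and the normalized Lebesgue measure. Let $\mu$ be the integral of the $\mu_q$ over $L$.

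For small $r>0$ put $\beta_t(y):=\exp_q(r\,ey)$ and $q_i(t):=\beta_t(y_i)$, so that $q_1=q$. For each fixed $y$, the map $t\mapsto\beta_t(y)$ is a submersion. It pushes $\mu$ to the volume of $L$, because the geodesic flow preserves the Liouville measure. Let $\iota_t^{ij}$ be the sphere of $(y_i,y_j)$ followed by the conformally symplectic map
\[
(y,\eta)\mapsto\bigl(\beta_t(y),\,r^2(\eta+\xi)\circ(d_y\beta_t)^{-1}\bigr).
\]
The norm of the last covector is $(1+O(r^2))r|\eta+\xi|$. So, with constants independent of $r$:
\begin{itemize}
\item $\iota_t^{ij}$ is $Cr$-Lipschitz and has image in $\{|p|<4r\}$. Its part in $\{|p|<r\}$ consists of the fiber discs over $q_i$ and $q_j$, each covered once.
\item On each component of $B$, $\iota_t^{ij}$ is a test family with $\kappa\leq Cr$. Near the image, $h_v$ is the sum of $\pm\langle p,(\partial_v\beta_t)\circ\beta_t^{-1}\rangle$ and a function on the base of size $O(r^2|v|)$, which accounts for the change of $\xi$. We cut it off inside the chart and inside $\{|p|<5r\}$.
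\end{itemize}
In particular, with a fixed sign,
\begin{equation}\label{hv}
h_v(q_i,p)-h_v(q_i,0)=\pm\langle p,dq_i(v)\rangle\qquad\mbox{for }|p|<r.
\end{equation}

\begin{lem}\label{crofton}
For almost every $t$, $\iota_t^{ij}$ is transverse to $L'$. For a Borel set $Z\subset L'$, the set of $t$ for which the image of $\iota_t^{ij}$ meets $Z$ has measure at most $C\vol(Z)$.
\end{lem}

\begin{proof}
The evaluation map $B\times S^n\to M$ is a submersion, so the first claim is Sard's theorem. Volume on $L'$ is Hausdorff measure, so for the second it suffices to show that a ball of radius $\rho<r$ is met for a set of $t$ of measure at most $C\rho^n$.

Choose a $(\rho/r)$-net of at most $C(r/\rho)^n$ points in $S^n$. If the ball is met, some point of the net is mapped into the concentric ball of radius $C\rho$. For a given point of the net, the condition on the base point has measure at most $C\rho^n$. Given $(q,e)$, the condition on the covector confines $\xi$ to a set of measure at most $C(\rho/r)^n$. The product of the three bounds is $C\rho^n$.
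\end{proof}

Let $L'_r:=L'\cap\{|p|<r\}$, and let $N_r(q)$ be the number of its points over $q$. Put
\[
m_r:=\vol\bigl(L'\cap\{r\leq|p|<4r\}\bigr),\qquad Y_r:=Y\cap\{|\sigma|<r\}.
\]
Let $\sigma^r$ and $S^r$ be $\sigma$ and $S$ on $Y_r$, extended by zero.

\begin{thm}\label{tests}
For each small $r$ there is $\varepsilon(r)>0$ such that, if $d(L,L')<\varepsilon(r)$, then
\begin{equation}\label{count}
\int_L|N_r-1|\leq3\int_L(N_r-1)+Cm_r,
\end{equation}
and there is a Lipschitz function $f$ on $L$ with
\begin{equation}\label{prim}
\int_L|df-\sigma^r|\leq Cr\bigl(m_r+|L\setminus Y_r|\bigr).
\end{equation}
The constant $C$ does not depend on $r$.
\end{thm}

\begin{proof}
Let $\varepsilon(r)$ be given by Theorem \ref{det} for the three families. Let $B_0$ be the set of $t$ for which one of the three spheres meets $L'\setminus L'_r$. By Lemma \ref{crofton}, $\mu(B_0)\leq Cm_r$.

Put $N_{ij}(t):=N_r(q_i)+N_r(q_j)-2\geq-2$. Theorem \ref{det}(i) gives $N_{ij}\geq0$ almost everywhere outside $B_0$. Hence
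\[
\int_B|N_{ij}|\,d\mu\leq\int_BN_{ij}\,d\mu+4\mu(B_0)\leq2\int_L(N_r-1)+Cm_r.
\]
Since $N_r(q_1)-1=\frac12(N_{12}+N_{13}-N_{23})$, this proves \eqref{count}.

Let $s^{ij}$ be the functions of Theorem \ref{det}(ii), all multiplied by the sign in \eqref{hv}. Define
\[
\tilde f:=\tfrac12(s^{12}+s^{13}-s^{23}),\qquad f(q):=\int_{B_q}\tilde f\,d\mu_q.
\]
For $X\in T_qL$, let $\tilde X$ be its lift which transports $e$ in parallel and keeps $\xi$ fixed. This transport preserves the measures $\mu_q$. So, for almost every $q$,
\[
df(X)=\int_{B_q}d\tilde f(\tilde X)\,d\mu_q,\qquad|d\tilde f(\tilde X)|\leq Cr|X|.
\]

Call $t$ {\it good} if $t\notin B_0$ and $q_1,q_2,q_3\in Y_r$. The other $t$ have measure at most $Cm_r+3|L\setminus Y_r|$. For good $t$, each of the three spheres meets $L'$ transversely in exactly two points. By \eqref{ds} and \eqref{hv},
\[
ds^{ij}(\tilde X)=\langle\sigma(q_i),dq_i(\tilde X)\rangle+\langle\sigma(q_j),dq_j(\tilde X)\rangle.
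\]
The terms at $q_2$ and $q_3$ cancel in $\tilde f$, leaving $d\tilde f(\tilde X)=\langle\sigma^r(q),X\rangle$. Since also $|\sigma^r|\leq r$, the norm $|df-\sigma^r|$ at $q$ is at most $Cr$ times the $\mu_q$-measure of the parameters that are not good. Integration gives \eqref{prim}.
\end{proof}

\section{\bf Blow-up of competitors}

Define $D_r:=\vol(L'\setminus L'_r)+\vol_0(L'_r)-\vol(L)$. By the area formula,
\[
D_r=\vol(L'\setminus L'_r)+\int_{L'_r}(1-j)\,d\vol_0+\int_L(N_r-1).
\]

\begin{lem}\label{deficit}
If $d(L,L')<\varepsilon(r)$, then
\begin{align}
D_r&\geq\int_{L'_r}(1-j)\,d\vol_0-Cm_r,\label{d1}\\
D_r&\geq cE-C\Bigl(m_r+\int_{L'_r}|p|^2\,d\vol_0\Bigr).\label{d2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{count},
\[
D_r+Cm_r\geq\vol(L'\setminus L'_r)+\int_{L'_r}(1-j)\,d\vol_0+\frac13\int_L|N_r-1|.
\]
This gives \eqref{d1}. The contribution of $L'\setminus L'_r$ to $E$, including $\int_L|N-N_r|$, is at most $C\vol(L'\setminus L'_r)$. This gives \eqref{d2}.
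\end{proof}

\begin{pro}\label{conv}
If $d(L,L_k)\to0$ and $\limsup\vol(L_k)\leq\vol(L)$, then $E_k\to0$.
\end{pro}

\begin{proof}
Fix a small $\varepsilon>0$ and consider the radii $r=4^{-i}\varepsilon$, $1\leq i\leq\lceil1/\varepsilon\rceil$. The corresponding regions $\{r\leq|p|<4r\}$ are disjoint. So any subsequence has a further subsequence along which $m_r\leq C\varepsilon$ for one of these $r$. For large $k$, \eqref{d2} gives
\[
\vol(L_k)-\vol(L)\geq D_r-Cr\geq cE_k-C\varepsilon.
\]
As $\varepsilon$ is arbitrary, $E_k\to0$.
\end{proof}

The last inequality also gives the lower semicontinuity of volume conjectured in \cite{cgg}. For exact minimality we need errors which are small compared with $E_k$.

\begin{thm}\label{blow}
Let $w_k\to0$ in $C^3$ be functions as in Lemma \ref{expand}, and put $V_k:=\vol+W_k$. Suppose that $L$ is critical for each $V_k$ among the $\Gamma_F$. Let $L_k\in\cL\setminus\{L\}$ satisfy
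\[
d(L,L_k)\to0,\qquad V_k(L_k)\leq V_k(L).
\]
Then $E_k\to0$, and along a subsequence $\sigma_k/\sqrt{E_k}\to dF$ in $L^2$, where $F\in W^{2,2}(L)$ is nonconstant and $Q(F)\leq0$.
\end{thm}

\begin{proof}
The assumptions give $\limsup\vol(L_k)\leq\vol(L)$, so $E_k\to0$ by Proposition \ref{conv}. Pass to the subsequence of Lemma \ref{compact}, with limit $u$. By that lemma and Lemma \ref{basic}, for each fixed $r$ and all large $k$,
\begin{equation}\label{bad}
\vol\bigl(L_k\setminus(L_k)_r\bigr)+|L\setminus(Y_k)_r|\leq CE_k,\qquad\int_L|\sigma_k-\sigma_k^r|=o(E_k),
\end{equation}
where $C$ does not depend on $r$. Also $\sigma_k^r/\sqrt{E_k}\to u$ strongly and $S_k^r/\sqrt{E_k}\to\nabla u$ weakly in $L^2$, since $|L\setminus(Y_k)_r|\to0$. By \eqref{prim} and \eqref{bad}, there are functions $f_k$ with
\begin{equation}\label{prim2}
\int_L|df_k-\sigma_k^r|\leq CrE_k.
\end{equation}
Thus $u$ is an $L^1$-limit of exact forms, and $u=dF$ with $F\in W^{2,2}$.

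Fix a small $\varepsilon>0$. Apply \eqref{bad} to the smallest of the radii in the proof of Proposition \ref{conv}. It follows that, for one of those radii $r<\varepsilon$ and along a further subsequence, $m_r\leq C\varepsilon E_k$.

We now expand the volume. On $(L_k)_r$, the densities of $\vol$ and $\vol_0$ differ by $O(r)$, and the part outside $Y_k'$ has volume $O(E_k)$. Over $(Y_k)_r$ we use \eqref{taylor} and Lemma \ref{basic}. This gives
\[
\vol(L_k)-\vol(L)=D_r+\int_L\langle b,\sigma_k^r\rangle+\int_LR(\sigma_k^r,S_k^r)+O(rE_k).
\]
By Lemma \ref{expand} and \eqref{bad},
\[
W_k(L_k)-W_k(L)=\int_L\langle b_{w_k},\sigma_k^r\rangle+o(E_k).
\]
The vector fields $b+b_{w_k}$ are bounded and divergence free. Hence \eqref{prim2} gives
\[
\int_L\langle b+b_{w_k},\sigma_k^r\rangle=\int_L\langle b+b_{w_k},\sigma_k^r-df_k\rangle=O(rE_k).
\]
The form $R$ has no term quadratic in $S$, so its integral divided by $E_k$ converges to $\int_LR(dF,\nabla^2F)$. Adding the two expansions and using $V_k(L_k)\leq V_k(L)$, we obtain
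\begin{equation}\label{limit}
\limsup\frac{D_r}{E_k}+\int_LR(dF,\nabla^2F)\leq C\varepsilon.
\end{equation}

We bound $D_r$ from below in two ways. First, by \eqref{d1},
\[
D_r+C\varepsilon E_k\geq\int_L\Bigl(\sqrt{1+|S_k^r|^2}-1\Bigr)\geq(\tfrac12-\varepsilon)\int_{\{|S_k^r|\leq\varepsilon\}}|S_k^r|^2.
\]
The measure of $\{|S_k^r|>\varepsilon\}$ tends to $0$, so removing this set does not change the weak limit. By weak lower semicontinuity and \eqref{limit},
\[
Q(F)\leq C\varepsilon+\varepsilon\int_L|\nabla^2F|^2.
\]
The function $F$ was chosen before $\varepsilon$, so $Q(F)\leq0$.

Secondly, suppose that $F$ is constant. Then
\[
\int_{(L_k)_r}|p|^2\,d\vol_0\leq C\int_L|\sigma_k|^2+Cr^2E_k\leq o(E_k)+C\varepsilon E_k.
\]
Now \eqref{d2} and \eqref{limit} give $c\leq C\varepsilon$, which is false for small $\varepsilon$.
\end{proof}

\section{\bf The proofs of Theorems \ref{main}, \ref{red} and Corollary \ref{tori}}

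\begin{proof}[Proof of Theorem \ref{red}]
Write $(F,G):=\int_L\langle dF,dG\rangle$ on functions modulo constants. We have $Q(F)\geq c\|\nabla^2F\|_{L^2}^2-C(F,F)$. So $Q$ has discrete spectrum with respect to $(\cdot,\cdot)$, with smooth eigenfunctions. Let $\phi_1,\dots,\phi_l$ be an orthonormal basis of the eigenspaces with nonpositive eigenvalue. Then $Q$ is positive definite on their orthogonal complement in $W^{2,2}/\R$. With $\chi$ as in the proof of Lemma \ref{bv}, put
\[
\Theta_i(L'):=\int_{L'}\chi\,\langle p,\nabla\phi_i\rangle\,d\vol,\qquad\Theta:=(\Theta_1,\dots,\Theta_l).
\]
This is a functional as in Lemma \ref{expand}, with vector field $\nabla\phi_i$.

We look for $(F,\lambda)\in C^{4,1/2}(L)/\R\times\R^l$ near zero such that $F$ is a critical point of $(\vol+\lambda\cdot\Theta)(\Gamma_F)$ and $\Theta(\Gamma_F)=\tau$. The linearization of this system at zero is
\[
(F,\lambda)\mapsto\Bigl(\mathcal PF+\sum_i\lambda_i\,d^*d\phi_i,\ \bigl((F,\phi_i)\bigr)_i\Bigr),
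\]
where $\mathcal P$ is the self-adjoint elliptic operator of order four with $\int F\,\mathcal PF=2Q(F)$. The first component takes values in the $C^{0,1/2}$ functions of mean zero, and the map is Fredholm of index zero. If $(F,\lambda)$ is in its kernel, pairing with $F$ gives $Q(F)=0$ with $F$ orthogonal to the $\phi_i$. Then $F$ is constant and $\lambda=0$. The implicit function theorem therefore gives a locally unique solution $(F_\tau,\lambda_\tau)$. By elliptic regularity $F_\tau$ is smooth, and $F_\tau\to0$ in $C^\infty$ as $\tau\to0$. Put $L_\tau:=\Gamma_{F_\tau}$. Let $\psi_\tau$ be the time one map of a fixed cut-off of $\pm F_\tau\circ\pi$, which near $L$ is the fiberwise translation by $dF_\tau$.

Suppose that the theorem fails for some $\delta$. Then there are counterexamples $L_k$ with $d(L,L_k)\to0$ and $\limsup\vol(L_k)\leq\vol(L)$. By Proposition \ref{conv} and Lemmas \ref{basic} and \ref{expand}, $\tau_k:=\Theta(L_k)\to0$. So for large $k$,
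\[
L_k\neq L_{\tau_k},\qquad\vol(L_k)\leq\vol(L_{\tau_k}).
\]
Put $\hat L_k:=\psi_{\tau_k}^{-1}(L_k)\neq L$ and $V_k(L'):=(\vol+\lambda_{\tau_k}\cdot\Theta)(\psi_{\tau_k}(L'))$. Since $\psi_{\tau_k}\to{\rm id}$ in $C^\infty$ and $\lambda_{\tau_k}\to0$, the functionals $V_k$ have the form required in Theorem \ref{blow}. By construction $L$ is critical for $V_k$, and $V_k(\hat L_k)\leq V_k(L)$ because $\Theta(L_k)=\Theta(L_{\tau_k})$. Moreover,
\[
d(L,\hat L_k)=d(L_{\tau_k},L_k)\leq d(L_{\tau_k},L)+d(L,L_k)\to0.
\]
Theorem \ref{blow}, applied to $\hat L_k$, gives a nonconstant $F$ with $Q(F)\leq0$.

On the other hand, $\Theta_i\circ\psi_{\tau_k}$ takes the same value on $\hat L_k$ and on $L$. Apply Lemma \ref{expand} to this functional, whose vector field tends to $\nabla\phi_i$, and divide by $\sqrt{E_k}$. In the limit we get $(F,\phi_i)=0$ for all $i$. Hence $Q(F)>0$, a contradiction.
\end{proof}

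\begin{proof}[Proof of Theorem \ref{main}]
For small $F$ we have $d(L,\Gamma_F)\leq\max F-\min F$, which gives one implication. Conversely, a smooth local minimizer is Hamiltonian stationary and satisfies $\vol(L_\tau)\geq\vol(L)$ for small $\tau$. Now apply Theorem \ref{red}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}]
Let $L\subset\C^n$ be the product torus with radii $\rho_i$ and angles $\theta_i$. It is Hamiltonian stationary, and $Q$ is diagonal in the Fourier basis. By Oh's second variation formula \cite{oh2}, its value on the mode $e^{\sqrt{-1}\,k\cdot\theta}$, $k\in\mathbb{Z}^n$, is a positive multiple of
\[
\sum_i\frac{k_i^2(k_i^2-1)}{\rho_i^4}+2\sum_{i<j}\frac{k_ik_j(k_ik_j+1)}{\rho_i^2\rho_j^2}.
\]
Every term is nonnegative. For $k\neq0$ the sum vanishes only if $k$ is $\pm e_i$ or $e_i-e_j$. So $Q\geq0$, and its null space is spanned by the restrictions of the real and imaginary parts of $z_i$ and $z_i\bar z_j$. These functions generate isometries.

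A torus orbit in $\C P^n$ lifts to a product torus in $S^{2n+1}\subset\C^{n+1}$. A Hamiltonian flow lifts to the flow of the $2$-homogeneous extension of the Hamiltonian, and lifting multiplies volume by $2\pi$. Hence the orbit is Hamiltonian stationary, and its $Q$ is given by the same expression on the modes with $\sum k_i=0$. Again $Q\geq0$, and the null space is generated by isometries.

In both cases, extend the $\phi_i$ to generators of isometries, and move $L$ by the time one maps of their small linear combinations. We obtain an $l$-parameter family of Hamiltonian stationary exact graphs, on which $\Theta$ is a local coordinate system. By local uniqueness these graphs are the $L_\tau$, with $\lambda_\tau=0$. Thus every $L_\tau$ is congruent to $L$, and Theorem \ref{red} for the distance (H) gives (i), together with the case of equality.

The spectral norm on $\C P^n$ is $C^0$-continuous by Shelukhin's theorem \cite{sh}. So Theorem \ref{red} for the distance (A) gives (ii). For (iii), enlarge the ball so that it contains $L$, and embed it symplectically in a rescaled $\C P^n$. Choose a compatible metric on $\C P^n$ which is Euclidean on the ball. The family $L_\tau$ depends only on a neighborhood of $L$, so the argument for (ii) applies.
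\end{proof}

\end{document}
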